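\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newproof{pf}{Proof}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The 1--2--3 Conjecture holds for hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assign positive integer weights to the edges of a hypergraph and colour each vertex with the sum of its incident weights. How many weights are needed to make this colouring proper? For graphs the 1--2--3 Conjecture, proved by Keusch, says that three are enough. We show that weights $1,2,3$ suffice to leave no edge monochromatic in every uniform hypergraph without isolated edges, whatever the size of its edges. This confirms a conjecture of Kalkowski, Karo\'nski and Pfender. We also show that if edges have at most $r$ vertices then, barring an obvious obstacle, $r^2-r+1$ weights suffice to make all sums within each edge distinct. This solves a problem of Bennett, Dudek, Frieze and Helenius, and matches their lower bound whenever $r-1$ is a prime power. For graphs we prove moreover that two weights, even taken from arbitrary lists, confine all conflicts to a forest. These results rest on a theorem on matrices, which we derive from the cohomology of hyperplane arrangements: every complex square matrix with no zero on its diagonal has two complementary submatrices, one with nonzero determinant and the other with nonzero permanent.
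\end{abstract}

\maketitle

\section{Introduction}

Let $H=(V,E)$ be a finite hypergraph. We allow repeated edges, and call $H$ \emph{simple} if it has none; all graphs are simple. We say that $H$ is \emph{$r$-uniform} if each of its edges has exactly $r$ vertices. For $v\in V$ let $E(v)$ be the set of edges containing $v$, and let $d_H(v)=|E(v)|$. A \emph{$k$-weighting} of $H$ is a function $\omega:E\to\{1,2,\ldots,k\}$, and the \emph{sum} of a vertex $v$ is $s(v):=\sum_{e\in E(v)}\omega(e)$. A weighting is \emph{weak} if every edge contains two vertices with different sums. It is \emph{strong} if the vertices of every edge have pairwise different sums.

Two vertices $u,v$ are \emph{twins} if $E(u)=E(v)$. Twins always have equal sums. A strong weighting can therefore exist only if no edge contains a pair of twins. A weak one can exist only if no edge is \emph{trivial}, i.e.\ consists of mutual twins. In a simple uniform hypergraph the trivial edges are exactly the \emph{isolated} ones, those disjoint from all other edges.

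For graphs weak and strong weightings are the same thing. Karo\'nski, {\L}uczak and Thomason~\cite{KLT} conjectured in 2004 that every graph without isolated edges has such a $3$-weighting. This \emph{1--2--3 Conjecture} has two natural extensions to hypergraphs.

\begin{conjecture}\label{WeakConj}
For every $r\geq 2$, each simple $r$-uniform hypergraph without isolated edges has a weak $3$-weighting.
\end{conjecture}

\begin{conjecture}\label{StrongConj}
For every $r\geq 2$ there is a constant $w(r)$ such that each $r$-uniform hypergraph in which no edge contains a pair of twins has a strong $w(r)$-weighting.
\end{conjecture}

The first was posed for $r=3$ by Kalkowski, Karo\'nski and Pfender~\cite{KKPhyper}; see also Bennett, Dudek, Frieze and Helenius~\cite{BDFH} for larger $r$. The second comes from~\cite{BDFH}.

The problem for graphs is a local version of the irregularity strength of Chartrand et al.~\cite{Chartrand}, where all sums must be distinct. The first constant bound, $30$, is due to Addario-Berry, Dalal, McDiarmid, Reed and Thomason~\cite{ADMRT}. After several improvements, Kalkowski, Karo\'nski and Pfender~\cite{KKP5} brought it down to $5$. Przyby{\l}o~\cite{Przybylo} confirmed the conjecture for graphs with minimum degree $\Omega(\log\Delta)$, where $\Delta$ is the maximum degree, and Keusch~\cite{Keusch} finally proved it in full, using cuts and flows. A parallel, algebraic line of research was started by Bartnicki, Grytczuk and Niwczyk~\cite{BGN}, who reduced a list version of the problem to the non-vanishing of certain permanents. In this way Cao~\cite{Cao} and Zhu~\cite{Zhu} showed that lists of size $17$ and $5$, respectively, are sufficient.

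Much less has been known about hypergraphs, where a change of one weight affects many sums at once. By~\cite{KKPhyper}, a hypergraph with no trivial edges and with edges of size at most $r$ has a weak $\max\{5,r+1\}$-weighting, and $r+1$ weights may be necessary if edges of size two are present. Both conjectures were verified for almost all uniform hypergraphs in~\cite{BDFH}. It was also shown there that $w(r)$, if it exists, is at least $r^2-r+1$ whenever $r-1$ is a prime power. We are not aware of a published upper bound for $w(r)$ with $r\geq 3$.

Our main contribution is a proof of both conjectures.

\begin{theorem}\label{WeakTh}
Let $H$ be a hypergraph without trivial edges in which every edge has at least $r_0$ and at most $r$ vertices. Then $H$ has a weak $(\lceil 2r/r_0\rceil+1)$-weighting. In particular, every simple uniform hypergraph without isolated edges has a weak $3$-weighting.
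\end{theorem}

\begin{theorem}\label{StrongTh}
Let $H$ be a hypergraph in which every edge has at most $r$ vertices and contains no pair of twins. Then $H$ has a strong $(r^2-r+1)$-weighting. More generally, for every integer $t\geq 1$ it has a $(t(r^2-r)+1)$-weighting such that $|s(u)-s(v)|\geq t$ for all distinct $u,v$ lying in a common edge.
\end{theorem}

The number $3$ in Theorem~\ref{WeakTh} is best possible for every $r\geq 2$. Theorem~\ref{StrongTh} is best possible, for every $t$, when $r=2$ or $r-1$ is a prime power (see Subsection~\ref{SubSharp}). Each of the two theorems contains Keusch's theorem, which we do not use. With $r_0=2$ and $r=3$, Theorem~\ref{WeakTh} lowers the bound $5$ of~\cite{KKPhyper} to the optimal $4$. With $r=t=2$, Theorem~\ref{StrongTh} says that five weights suffice to make the sums of neighbours in a graph differ by at least two, as conjectured by Baudon, Bensmail, Senhaji and Sopena~\cite{BBSS}.

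The same method shows how little is lost in a graph when the third weight is dropped.

\begin{theorem}\label{ForestTh}
Every graph $G$ contains a forest $F$ with the following property. If each edge of $G$ is given a list of two real numbers, then weights can be chosen from the lists so that $s(u)\neq s(v)$ for every edge $uv$ outside $F$.
\end{theorem}

In particular, every graph has a $2$-weighting in which each class of vertices with equal sums induces a forest. This settles the two-weight case of the relaxed problem introduced by Gao, Wang and Wu~\cite{GWW}. It does not settle the related conjecture of~\cite{PW,WZ} that all conflicts can be avoided when the vertices also receive weights from two-element lists; see~\cite{DQ} for recent progress on that problem.

All three theorems are deduced from one statement about matrices. For an $m\times m$ matrix $M$ and $I,J\subseteq[m]=\{1,\ldots,m\}$, let $M[I,J]$ be the submatrix with rows $I$ and columns $J$, and let $\overline{I}=[m]\smallsetminus I$. The empty matrix has determinant and permanent equal to $1$.

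\begin{theorem}\label{MatrixTh}
Let $M$ be a complex $m\times m$ matrix whose diagonal entries are all nonzero. Then there are $I,J\subseteq[m]$ with $|I|=|J|$ such that
$$\det M[I,J]\neq 0\qquad\text{and}\qquad \per M[\overline{I},\overline{J}]\neq 0.$$
\end{theorem}

\section{Outline of the Main Ideas}

Regard the weights as variables $x_e$. A requirement $s(u)\neq s(v)$ then says that a linear form in these variables does not vanish. By the Combinatorial Nullstellensatz, $k+1$ weights suffice if we can find a matrix with nonzero permanent whose rows correspond to the forms and whose columns correspond to the variables, each variable being used at most $k$ times. This use of permanents goes back to Alon and Tarsi~\cite{AT}, and in the present context to~\cite{BGN}. It is easy to decide, by Hall's theorem, whether such a permanent can have a nonzero term. The difficulty is that the terms may cancel.

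Theorem~\ref{MatrixTh} limits the damage that cancellation can do. Once there is a nonzero term, we obtain a nonzero permanent after deleting some \emph{linearly independent} rows and equally many columns. In a graph, independent rows correspond to a forest, and this gives Theorem~\ref{ForestTh}. If no requirement may be lost, we write every row twice, since an independent set cannot contain both copies. Theorems~\ref{WeakTh} and~\ref{StrongTh} thus come down to checking Hall's condition with repeated rows, and the counting gives exactly the stated bounds.

To prove Theorem~\ref{MatrixTh}, let $\ell_1,\ldots,\ell_m$ be the linear forms given by the rows of $M$, and let $\Phi=\prod_i \ell_i/x_i$. Up to nonzero constants, the products $\det M[I,J]\cdot\per M[\overline I,\overline J]$ are the integrals over a torus of the forms $\Phi\eta$, where $\eta$ is a wedge product of $m$ of the forms $d\ell_i/\ell_i$ and $dx_j/x_j$. We show that a linear combination of these forms $\Phi\eta$ is cohomologous to $\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_m}{x_m}$, whose integral is not zero. The argument follows the method by which Esnault, Schechtman and Viehweg~\cite{ESV} computed the cohomology of local systems on the complement of a hyperplane arrangement. Their non-resonance hypothesis need not hold here. However, we need to represent just one cohomology class, and for this the nonzero diagonal is enough.

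\section{Tools}

Besides Hall's theorem, the only combinatorial tool we use is the following result of Alon~\cite{Alon}.

\begin{theorem}[\textbf{Combinatorial Nullstellensatz}]\label{CN}
Let $P\in\mathbb{R}[x_1,\ldots,x_n]$ have degree $\kappa_1+\cdots+\kappa_n$, and suppose that the coefficient of $x_1^{\kappa_1}\cdots x_n^{\kappa_n}$ in $P$ is nonzero. If $L_j\subseteq\mathbb{R}$ and $|L_j|>\kappa_j$ for all $j$, then $P$ is nonzero at some point of $L_1\times\cdots\times L_n$.
\end{theorem}

The remaining tools are needed only in Section~\ref{SecMatrix}. Let $\mathcal{H}$ be a finite family of nonzero linear forms on $\mathbb{C}^m$, and let $U$ be the set of points at which none of them vanishes. Let $A^p$ be the $\mathbb{C}$-linear span of the closed holomorphic forms
$$\frac{dh_1}{h_1}\wedge\cdots\wedge\frac{dh_p}{h_p},\qquad h_1,\ldots,h_p\in\mathcal{H},$$
on $U$, with $A^0=\mathbb{C}$.

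\begin{theorem}[\textbf{Brieskorn}~\cite{Brieskorn}]\label{BrieskornTh}
For every $p$, each class in $H^p(U,\mathbb{C})$ is the de Rham class of a form in $A^p$.
\end{theorem}

By Hironaka's resolution of singularities~\cite{Hironaka}, $U$ is a dense Zariski open subset of a smooth projective variety $X$ such that $D=X\smallsetminus U$ is a divisor with simple normal crossings. We work in the analytic topology. The irreducible components $D_1,\ldots,D_N$ of $D$ are smooth, and near any point of $X$ there are coordinates $z_1,\ldots,z_m$ in which the components through this point are $\{z_1=0\},\ldots,\{z_b=0\}$ for some $b\geq 0$. The sheaf $\Omega^p(\log D)$ of \emph{logarithmic $p$-forms} is locally free over the holomorphic functions. A local basis consists of the wedge products of $p$ of the forms
\begin{equation}\label{LocalBasis}
\frac{dz_1}{z_1},\ \ldots,\ \frac{dz_b}{z_b},\ dz_{b+1},\ \ldots,\ dz_m .
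\end{equation}

\begin{theorem}[\textbf{Deligne}~{\cite[3.2.13]{Deligne}}]\label{DeligneTh}
For every $j$,
$$\dim H^j(U,\mathbb{C})=\sum_{p+q=j}\dim H^q(X,\Omega^p(\log D)).$$
\end{theorem}

We use these two theorems through the following consequence, observed in~\cite{ESV}.

\begin{corollary}\label{Vanishing}
For every $p$ we have $H^0(X,\Omega^p(\log D))=A^p$, and $H^q(X,\Omega^p(\log D))=0$ for all $q>0$.
\end{corollary}

\begin{pf}
Each $h\in\mathcal{H}$ is a rational function on $X$ with no zeros or poles in $U$. Locally it is therefore a nowhere vanishing holomorphic function times a product of integer powers of $z_1,\ldots,z_b$, and so $dh/h$ is logarithmic. Hence $A^j\subseteq H^0(X,\Omega^j(\log D))$. By Theorem~\ref{BrieskornTh}, $\dim A^j\geq\dim H^j(U,\mathbb{C})$. Thus $A^j$ accounts for the whole sum in Theorem~\ref{DeligneTh}, for every $j$. \qed
\end{pf}

\section{Proof of Theorem~\ref{MatrixTh}}\label{SecMatrix}

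Let $M=(a_{ij})$, where $m\geq 1$ and $a_{ii}\neq 0$ for all $i$. Set $\ell_i:=\sum_j a_{ij}x_j$. We use the notation of the previous section for the family $\mathcal{H}=\{x_1,\ldots,x_m,\ell_1,\ldots,\ell_m\}$, and define
$$\Phi:=\prod_{i=1}^m\frac{\ell_i}{x_i},\qquad\qquad \eta_0:=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_m}{x_m}.$$
For a holomorphic $m$-form $\sigma$ on $U$, let $[\sigma]\in H^m(U,\mathbb{C})$ be its de Rham class. In Subsections~\ref{SubOrders} and~\ref{SubRepresent} we show that $[\eta_0]=[\Phi\eta]$ for some $\eta\in A^m$. In Subsection~\ref{SubIntegrate} we integrate this equality.

\subsection{Prescribing Orders along the Boundary}\label{SubOrders}

For $c=(c_1,\ldots,c_N)\in\mathbb{Z}^N$ let
$$K^p(c):=\Omega^p(\log D)\otimes\mathcal{O}_X\Big(-\sum_{a=1}^N c_aD_a\Big),$$
regarded as a sheaf of meromorphic forms on $X$. Explicitly, suppose that the components through a given point are numbered so that $D_a=\{z_a=0\}$ for $a\leq b$. Near this point the sections of $K^p(c)$ are the forms $z^c\alpha$, where $z^c=z_1^{c_1}\cdots z_b^{c_b}$ and $\alpha$ is logarithmic. Since
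$$d(z^c\alpha)=z^c\Big(d\alpha+\sum_{a\leq b}c_a\frac{dz_a}{z_a}\wedge\alpha\Big),$$
the exterior derivative makes $K^\bullet(c)$ a complex of sheaves. Its restriction to $U$ is the holomorphic de Rham complex of $U$. Restriction therefore gives a map on hypercohomology,
$$\mathbb{H}^m(X,K^\bullet(c))\longrightarrow H^m(U,\mathbb{C}),$$
and we denote its image by $W(c)$. A global section $\sigma$ of $K^m(c)$ is closed, being of top degree. It thus defines a hypercohomology class, which is mapped to $[\sigma]$. Hence
\begin{equation}\label{SectionInW}
[\sigma]\in W(c)\qquad\text{for every }\sigma\in H^0(X,K^m(c)).
\end{equation}

The proof of the next lemma is a standard local computation, cf.~\cite[\S 2]{EV}.

\begin{lemma}\label{SignLemma}
The space $W(c)$ depends only on the set $\{a: c_a>0\}$.
\end{lemma}

\begin{pf}
Suppose that $c_a\neq 0$, and let $c'$ be obtained from $c$ by increasing $c_a$ by one. Any two vectors with the same set of positive coordinates are joined by a sequence of such steps and their inverses. It therefore suffices to prove that $W(c')=W(c)$.

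The complex $K^\bullet(c')$ is a subcomplex of $K^\bullet(c)$, and the two coincide outside $D_a$. Take a point of $D_a$, with coordinates as above, and let $\iota$ be contraction with the vector field $\theta=z_a\,\partial/\partial z_a$. This contraction sends each of the forms~(\ref{LocalBasis}) to $0$ or $1$, so it preserves both complexes. By Cartan's formula, $d\iota+\iota d$ is the Lie derivative along $\theta$, and it annihilates the forms~(\ref{LocalBasis}). If $\beta$ is a wedge product of these forms and $g$ is holomorphic, then consequently
$$(d\iota+\iota d)(z^cg\beta)=c_a\,z^cg\beta+z_az^c\frac{\partial g}{\partial z_a}\beta .$$
The last term lies in $K^\bullet(c')$. So $d\iota+\iota d$ acts on the stalk of $K^\bullet(c)/K^\bullet(c')$ as multiplication by $c_a\neq 0$, and this stalk is an exact complex.

The inclusion $K^\bullet(c')\subseteq K^\bullet(c)$ is thus a quasi-isomorphism, and induces an isomorphism on hypercohomology. As it is the identity over $U$, we obtain $W(c')=W(c)$. \qed
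\end{pf}

\subsection{Representing the Class of $\eta_0$}\label{SubRepresent}

Let $\nu_a:=\ord_{D_a}\Phi$ be the order of the rational function $\Phi$ along $D_a$. Let $\nu^*_a:=1$ if $\nu_a>0$, and $\nu^*_a:=0$ otherwise. By Lemma~\ref{SignLemma},
\begin{equation}\label{SameW}
W(\nu)=W(\nu^*).
\end{equation}

Locally $\Phi$ equals $z^\nu$ times a nowhere vanishing holomorphic function. Multiplication by $\Phi$ is therefore an isomorphism of sheaves from $\Omega^p(\log D)$ to $K^p(\nu)$. By Corollary~\ref{Vanishing}, each $K^p(\nu)$ has no higher cohomology, and its space of global sections is $\Phi A^p$. The hypercohomology of a bounded complex of sheaves with no higher cohomology is the cohomology of its complex of global sections. Hence
\begin{equation}\label{Wnu}
W(\nu)=\{[\Phi\eta]:\ \eta\in A^m\}.
\end{equation}

We next show that $\eta_0$ is a global section of $K^m(\nu^*)$. This is where the diagonal of $M$ is used. The form $\eta_0$ is a global section of the line bundle $\Omega^m(\log D)$, and we must check that this section vanishes along every $D_a$ with $\nu_a>0$. Fix such an $a$. Since $\nu_a=\sum_i\ord_{D_a}(\ell_i/x_i)$, there is an $i$ with $\ord_{D_a}(\ell_i/x_i)>0$. Let $\eta_i\in A^m$ be obtained from $\eta_0$ by replacing the factor $dx_i/x_i$ with $d\ell_i/\ell_i$. Then $\eta_i=(a_{ii}x_i/\ell_i)\,\eta_0$, and as $a_{ii}\neq 0$,
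$$\eta_0=\frac{1}{a_{ii}}\cdot\frac{\ell_i}{x_i}\cdot\eta_i .$$
Here $\eta_i$ is a global section of $\Omega^m(\log D)$, while $\ell_i/x_i$ has positive order along $D_a$. So the section $\eta_0$ vanishes along $D_a$, as required.

By~(\ref{SectionInW}), $[\eta_0]\in W(\nu^*)$. Together with~(\ref{SameW}) and~(\ref{Wnu}) this gives
\begin{equation}\label{Cohomologous}
[\eta_0]=[\Phi\eta]\qquad\text{for some }\eta\in A^m.
\end{equation}

\subsection{Integrating over a Torus}\label{SubIntegrate}

Let $\gamma$ be the torus $\{x\in\mathbb{C}^m: |x_j|=\varepsilon^j\text{ for all }j\}$. If $\varepsilon>0$ is small enough, then on $\gamma$ the first nonzero term of each $\ell_i$ has larger modulus than the sum of the others, so $\gamma\subseteq U$. For a Laurent polynomial $R$ in $x_1,\ldots,x_m$, the integral $\int_\gamma R\,\eta_0$ is $(2\pi\sqrt{-1})^m$ times the constant term of $R$. In particular, (\ref{Cohomologous}) yields
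$$\int_\gamma\Phi\eta=\int_\gamma\eta_0\neq 0.$$
The space $A^m$ is spanned by the forms
$$\eta_{I,J}:=\bigwedge_{i\in I}\frac{d\ell_i}{\ell_i}\wedge\bigwedge_{j\in\overline J}\frac{dx_j}{x_j}=\pm\det M[I,J]\cdot\frac{\prod_{j\in J}x_j}{\prod_{i\in I}\ell_i}\cdot\eta_0,$$
where $I,J\subseteq[m]$ and $|I|=|J|$. Hence $\int_\gamma\Phi\eta_{I,J}\neq 0$ for some $I$ and $J$. Now
$$\Phi\,\eta_{I,J}=\pm\det M[I,J]\cdot\frac{\prod_{i\in\overline I}\ell_i}{\prod_{j\in\overline J}x_j}\cdot\eta_0 .$$
The constant term of the last fraction is the coefficient of $\prod_{j\in\overline J}x_j$ in $\prod_{i\in\overline I}\ell_i$, which equals $\per M[\overline I,\overline J]$. Therefore $\det M[I,J]\cdot\per M[\overline I,\overline J]\neq 0$. \qed

\section{Proofs of Theorems~\ref{WeakTh}, \ref{StrongTh} and~\ref{ForestTh}}

We first restate Theorem~\ref{MatrixTh} as a tool for avoiding prescribed values of linear forms (Subsection~\ref{SubAvoid}). Theorems~\ref{WeakTh} and~\ref{ForestTh} are then proved in Subsections~\ref{SubSplit}--\ref{SubForest}, and Theorem~\ref{StrongTh} in Subsection~\ref{SubStrong}.

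We associate a variable $x_e$ with each edge $e$, and write $S_v:=\sum_{e\in E(v)}x_e$. The \emph{support} $\supp\ell$ of a linear form $\ell$ is the set of edges whose variables have nonzero coefficients in $\ell$. Thus $\supp(S_u-S_v)$ consists of the edges that contain exactly one of $u,v$. We say that these edges \emph{separate} $u$ and $v$.

\subsection{Avoiding Values of Linear Forms}\label{SubAvoid}

\begin{lemma}\label{AvoidLemma}
Let $\ell_1,\ldots,\ell_p$ be real linear forms in the variables $x_e$, $e\in E$. Let $\mu_1,\ldots,\mu_p$ and $k$ be positive integers such that
\begin{equation}\label{HallCond}
\sum_{i:\ \supp\ell_i\subseteq T}\mu_i\leq k|T|\qquad\text{for every }T\subseteq E.
\end{equation}
Then there is a set $B\subseteq[p]$ such that the forms $\ell_i$, $i\in B$, are linearly independent and the following holds. Let $L_e\subseteq\mathbb{R}$, $e\in E$, be sets of size $k+1$. Let $Z_1,\ldots,Z_p\subseteq\mathbb{R}$ satisfy $|Z_i|\leq\mu_i-1$ for $i\in B$ and $|Z_i|\leq\mu_i$ for $i\notin B$. Then there is $\omega\in\prod_{e\in E}L_e$ with $\ell_i(\omega)\notin Z_i$ for all $i$.
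\end{lemma}

\begin{pf}
Form a matrix with $\mu_i$ rows for each $i$ and $k$ columns for each $e$. Its entry in a row for $i$ and a column for $e$ is the coefficient of $x_e$ in $\ell_i$. Take any set of rows, and let $T$ be the union of the supports of their forms. These rows have nonzero entries in exactly $k|T|$ columns, and by~(\ref{HallCond}) there are at most $k|T|$ of them. By Hall's theorem we may therefore select and order some of the columns so that, with all the rows, they form a square matrix $M$ with no zero on the diagonal.

Let $I,J$ be given by Theorem~\ref{MatrixTh}, and let $B$ be the set of those $i$ which have a row in $I$. As $\det M[I,J]\neq 0$, each $i\in B$ has exactly one row in $I$, and the forms $\ell_i$, $i\in B$, are linearly independent. Set $\mu_i':=\mu_i-1$ for $i\in B$ and $\mu'_i:=\mu_i$ otherwise. Let $\kappa_e\leq k$ be the number of columns for $e$ in $\overline J$. Expanding the permanent, we see that $\per M[\overline I,\overline J]$ is $\prod_e\kappa_e!$ times the coefficient of $\prod_e x_e^{\kappa_e}$ in $\prod_i\ell_i^{\mu_i'}$. This coefficient is thus nonzero.

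Enlarge each $Z_i$ to a set of size exactly $\mu'_i$, and let
$$P:=\prod_{i=1}^p\prod_{\zeta\in Z_i}(\ell_i-\zeta).$$
The homogeneous part of $P$ of highest degree is $\prod_i\ell_i^{\mu'_i}$. By Theorem~\ref{CN}, $P(\omega)\neq 0$ for some $\omega\in\prod_e L_e$. \qed
\end{pf}

\subsection{Splitting Edges}\label{SubSplit}

Suppose that every edge of $H$ has at least $r_0$ and at most $r$ vertices. An edge $f$ \emph{splits} an edge $e$ if both $e\cap f$ and $e\smallsetminus f$ are nonempty. An edge is thus trivial exactly when no edge splits it. Call $e$ \emph{minimal} if no edge is a proper subset of $e$. Call $e$ \emph{covered} if each of its vertices lies in an edge that splits $e$.

Let $E^*\subseteq E$ consist of the minimal covered edges, where we keep only one copy of a repeated edge. For $Y\subseteq E^*$, let $N(Y)$ be the set of edges of $H$ that split at least one member of $Y$.

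\begin{lemma}\label{SplitLemma}
For every $Y\subseteq E^*$ we have $|N(Y)|\geq\frac{r_0}{r}|Y|$.
\end{lemma}

\begin{pf}
Let $Y_0$ consist of those members of $Y$ which are disjoint from all its other members. By minimality, two distinct intersecting members of $E^*$ split each other. Hence $Y\smallsetminus Y_0\subseteq N(Y)$.

No edge in $N(Y_0)$ belongs to $Y$, by the choice of $Y_0$. The members of $Y_0$ are pairwise disjoint and covered, so the edges in $N(Y_0)$ together contain at least $r_0|Y_0|$ vertices. Thus $r|N(Y_0)|\geq r_0|Y_0|$, and
$$|N(Y)|\geq|Y\smallsetminus Y_0|+|N(Y_0)|\geq\frac{r_0}{r}|Y|,$$
as claimed. \qed
\end{pf}

\subsection{Weak Weightings}\label{SubWeak}

We now prove Theorem~\ref{WeakTh}. Every edge contains a minimal one, so it suffices to obtain two different sums in each minimal edge.

Suppose first that $e$ is not covered, and let $u\in e$ lie in no edge that splits $e$. Then every edge containing $u$ contains all of $e$. As $e$ is not trivial, some edge $f$ splits it. For $v\in e\cap f$ we have $E(u)\subsetneq E(v)$, and so $s(u)<s(v)$ for any positive weights. It remains to deal with the edges in $E^*$.

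Let $k:=\lceil 2r/r_0\rceil$. By Lemma~\ref{SplitLemma}, $k|N(Y)|\geq 2|Y|$ for all $Y\subseteq E^*$. Apply Hall's theorem with two copies of each member of $E^*$ and $k$ copies of each edge of $H$. It assigns to every $e\in E^*$ two edges $f_e,f'_e$, possibly equal, which split $e$, in such a way that each edge of $H$ is used at most $k$ times in total.

The pairs of vertices of $e$ separated by $f_e$ form a complete bipartite graph on $e$, which is connected. One of these pairs, say $u_e,v_e$, therefore joins $e\cap f'_e$ with $e\smallsetminus f'_e$. Set $\ell_e:=S_{u_e}-S_{v_e}$ and $\mu_e:=2$. Both $f_e$ and $f'_e$ belong to $\supp\ell_e$, so for every $T\subseteq E$,
$$2\,|\{e\in E^*:\ \supp\ell_e\subseteq T\}|\leq k|T|.$$
This is condition~(\ref{HallCond}). Apply Lemma~\ref{AvoidLemma} with all lists equal to $\{1,\ldots,k+1\}$ and with $Z_e=\{0\}$, a set of size $\mu_e-1$. We obtain a $(k+1)$-weighting with $s(u_e)\neq s(v_e)$ for every $e\in E^*$, and this weighting is weak. \qed

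\subsection{Two Weights}\label{SubForest}

To prove Theorem~\ref{ForestTh}, regard $G$ as a $2$-uniform hypergraph. Then $E^*$ consists of the edges with both ends of degree at least two. By Lemma~\ref{SplitLemma} with $r_0=r=2$ and by Hall's theorem, there are pairwise distinct edges $f_e$, $e\in E^*$, such that $f_e$ splits $e$. For $e=uv\in E^*$ set $\ell_e:=S_u-S_v$ and $\mu_e:=1$. Since $f_e\in\supp\ell_e$, condition~(\ref{HallCond}) holds with $k=1$.

Let $B\subseteq E^*$ be given by Lemma~\ref{AvoidLemma}, and let $F$ be the subgraph with edge set $B\cup(E\smallsetminus E^*)$. An edge outside $E^*$ lies on no cycle. The forms $\ell_e$ along a cycle, taken with suitable signs, add up to zero, so $B$ contains no cycle either. Thus $F$ is a forest, and it does not depend on the lists. Given the lists, Lemma~\ref{AvoidLemma} with $Z_e=\emptyset$ for $e\in B$ and $Z_e=\{0\}$ for $e\in E^*\smallsetminus B$ yields the required weights. \qed

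\subsection{Strong Weightings}\label{SubStrong}

We prove a more general statement, in which the pairs to be distinguished are prescribed by a graph $\Gamma$.

\begin{theorem}\label{GeneralTh}
Let $r\geq 2$, and let $H=(V,E)$ be a hypergraph whose edges have at most $r$ vertices. Let $\Gamma$ be a graph on $V$ in which no two twins of $H$ are adjacent. Suppose that $\lambda\geq r-1$ is a real number such that $d_\Gamma(v)\leq\lambda\, d_H(v)$ for all $v\in V$. Then for every integer $t\geq 1$, $H$ has a $(\lceil t\lambda r\rceil+1)$-weighting with $|s(u)-s(v)|\geq t$ for every edge $uv$ of $\Gamma$.
\end{theorem}

\begin{pf}
Call an ordered pair $(u,v)$ \emph{active} if $uv$ is an edge of $\Gamma$ and $E(u)\not\subseteq E(v)$. The ends of an edge of $\Gamma$ are not twins, so we may name them $u,v$ in such a way that $(u,v)$ is active. Set $\ell_{uv}:=S_u-S_v$, and
$$
\begin{array}{lll}
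\mu_{uv}:=2t, & Z_{uv}:=\{\zeta\in\mathbb{Z}:\ |\zeta|<t\}, & \text{if $(v,u)$ is also active;}\\[2pt]
\mu_{uv}:=t, & Z_{uv}:=\{\zeta\in\mathbb{Z}:\ 0<\zeta<t\}, & \text{otherwise.}
\end{array}
$$
In both cases $|Z_{uv}|=\mu_{uv}-1$. In the second case $E(v)\subsetneq E(u)$, so $\ell_{uv}$ is positive for all positive weights. For any weighting $\omega$, the condition $\ell_{uv}(\omega)\notin Z_{uv}$ thus implies $|s(u)-s(v)|\geq t$. By Lemma~\ref{AvoidLemma} it remains to verify~(\ref{HallCond}) for $k=\lceil t\lambda r\rceil$.

Fix $T\subseteq E$. For $u\in V$, let $n_T(u)$ be the number of active pairs $(u,v)$ such that all edges separating $u$ and $v$ belong to $T$. The left-hand side of~(\ref{HallCond}) equals $t\sum_u n_T(u)$. We claim that
\begin{equation}\label{nTBound}
n_T(u)\leq\lambda\,|E(u)\cap T|.
\end{equation}
If $E(u)\cap T=\emptyset$, then $n_T(u)=0$, because an active pair $(u,v)$ is separated by an edge containing $u$. If $E(u)\subseteq T$, then $n_T(u)\leq d_\Gamma(u)\leq\lambda\,|E(u)\cap T|$. In the remaining case $|E(u)\cap T|\geq 1$ and $u$ lies in an edge $f\notin T$. Every vertex $v$ counted by $n_T(u)$ must then lie in $f$, so $n_T(u)\leq r-1\leq\lambda$. This proves~(\ref{nTBound}). Consequently,
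$$t\sum_{u\in V}n_T(u)\leq t\lambda\sum_{e\in T}|e|\leq t\lambda r|T|\leq k|T|,$$
as required. \qed
\end{pf}

Theorem~\ref{StrongTh} is trivial for $r=1$. For $r\geq 2$, let $\Gamma$ join every two vertices that lie in a common edge of $H$. Then $d_\Gamma(v)\leq(r-1)d_H(v)$ for all $v$, so Theorem~\ref{StrongTh} follows from Theorem~\ref{GeneralTh} with $\lambda=r-1$. \qed

\medskip
Other choices of $\Gamma$ are also of interest. Let $H$ be a graph with $n$ vertices, minimum degree $\delta\geq 1$ and no isolated edges. Taking $\Gamma$ complete and $\lambda=(n-1)/\delta$, we find that the irregularity strength of $H$ is at most $\lceil 2(n-1)/\delta\rceil+1$. This improves the general bound $6\lceil n/\delta\rceil$ of~\cite{KKPirr}, although for large $\delta$ and $n/\delta$ the asymptotic result of Przyby{\l}o and Wei~\cite{PWei} is stronger.

\subsection{Sharpness of the Bounds}\label{SubSharp}

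Let $e_1,\ldots,e_6$ be the consecutive edges of the cycle $C_6$. The sums at the ends of $e_i$ differ by $\omega(e_{i+1})-\omega(e_{i-1})$, with indices modulo $6$. In a weak weighting $e_1,e_3,e_5$ must therefore have three different weights. Replace every second vertex of the cycle with $r-1$ twins. The result is a simple $r$-uniform hypergraph without isolated edges which has no weak $2$-weighting. So the number $3$ in Theorem~\ref{WeakTh} cannot be lowered for any $r\geq 2$. In the same way $C_6$ shows that Theorem~\ref{StrongTh} is sharp for $r=2$ and all $t$.

For $r\geq 3$ we use projective planes, following~\cite{BDFH}. Suppose that $r-1$ is a prime power, and take a projective plane of order $r-1$. Let the vertices of $H$ be the pairs $(p,L)$, where $p$ is a point on the line $L$. For each point $p$, the $r$ pairs containing $p$ form an edge $e_p$. For each line $L$, the $r$ pairs containing $L$ form an edge $e_L$. This hypergraph is $r$-uniform and has no twins. Any two points $p,p'$ lie on a common line $L$, and the sums of the vertices $(p,L),(p',L)\in e_L$ differ by $\omega(e_p)-\omega(e_{p'})$. In a weighting as in Theorem~\ref{StrongTh}, the weights of the $r^2-r+1$ edges $e_p$ must thus differ pairwise by at least $t$. The largest of them is then at least $t(r^2-r)+1$.

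\end{document}
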